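\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Var}{\operatorname{Var}}

\title[Depinning from an arbitrary wall]{Depinning from an arbitrary wall in half-space last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article has three aims. First, we show that the phases of a directed polymer near an attractive wall do not depend on the wall being exactly solvable. For half-space exponential last passage percolation with arbitrary i.i.d.\ wall weights whose upper tail is $o(x^{-3})$, there is a single critical attraction. Fluctuations are Tracy--Widom GSE everywhere below it, of order $n^{1/3}$ at it, and Gaussian everywhere above it. The tail exponent $3$ is optimal. Second, we prove that the transition is continuous and of finite order. Third, we prove a Hardy-type inequality, on which the other results rest: bulk disorder repels paths from a wall like a $1/x$ potential.
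\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Context}

Three themes meet in this article: the unbinding of a directed polymer from a wall, the universality of boundary conditions in the KPZ class, and the repulsion that bulk disorder creates near a wall.

Our starting point is the stochastic heat equation on the half-line,
$$\partial_TZ=\tfrac12\partial_X^2Z+Z\xi,\qquad \partial_XZ(T,0)=AZ(T,0).$$
Parekh \cite{Par19} identified the law of its solution at the boundary with that of the boundary derivative of a Dirichlet solution. His motivation was a phase diagram which goes back to Kardar \cite{Kar85}. For $A<-1/2$ the polymer is bound to the wall, and its free energy has Gaussian fluctuations. For $A>-1/2$ the wall acts on large scales as if it were absorbing, and the fluctuations are Tracy--Widom GSE. At $A=-1/2$ they are Tracy--Widom GOE.

This picture is now a theorem for solvable models. See \cite{BR01,BBCS18} for last passage percolation, and \cite{BW23,IMS22} for the log-gamma polymer and the KPZ equation. Process-level limits at zero temperature were recently obtained in \cite{DZ26,Che26}. All these results need wall weights taken from a one-parameter family matched algebraically to the bulk. The physical prediction makes no such distinction, and is meant to apply to every short-range wall. We study this question at zero temperature.

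Let $(w_{i,j})_{(i,j)\in\Z^2}$ be i.i.d.\ exponential variables of mean one. Let $(\omega_i)_{i\in\Z}$ be i.i.d.\ copies of a real random variable $\omega$, independent of $w$, and let $h\in\R$. Give weight $w_{i,j}$ to each vertex with $i>j$, and weight $\omega_i+h$ to the wall vertex $(i,i)$. Let $L^h_n$ be the largest weight of an up-right path from $(0,0)$ to $(n,n)$ in the octant $\{i\ge j\}$, where the two endpoints are not counted. The excess free energy is
$$F(h):=\lim_{n\to\infty}L_n^h/n-4 .$$
The limit exists almost surely, and $4$ is the value for the model without a wall. Our only assumption on the wall is
\begin{equation}\label{tail}
\lim_{x\to\infty}x^3\,\P(\omega>x)=0,
\end{equation}
which holds if $\omega_+$ has a third moment.

\begin{thm}\label{main}
Assume \eqref{tail}. There is $h_c\in\R$ such that $F(h)=0$ for $h\le h_c$ and $F(h)>0$ for $h>h_c$, and the following hold.
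\begin{enumerate}
\item For every $h<h_c$ and $y\in\R$,
$$\lim_{n\to\infty}\P\Big(\frac{L_n^h-4n}{2^{4/3}n^{1/3}}\le y\Big)=F_{\mathrm{GSE}}(y).$$
\item At $h=h_c$ we have $|\E L_n^h-4n|\le Cn^{1/3}$ and $cn^{2/3}\le\Var L_n^h\le Cn^{2/3}$ for large $n$.
\item For every $h>h_c$, the variable $n^{-1/2}\big(L_n^h-(4+F(h))n\big)$ converges in law to a nondegenerate centered Gaussian.
\item There is $\beta<\infty$, not depending on the law of $\omega$, such that for small $\delta>0$,
$$c\,\delta^{\beta}\le F(h_c+\delta)\le C\delta^{4/3}.$$
\end{enumerate}
If instead $\limsup_{x\to\infty}x^3\P(\omega>x)=\infty$, then $F(h)>0$ for every $h$.
\end{thm}

We normalize $F_{\mathrm{GSE}}$ as in \cite{BBCS18}. The central statement is (1): every wall strictly below its threshold is asymptotically a Dirichlet wall, however close to the threshold it is.

Let us compare this with earlier work. When the wall weights are exponential of rate $\varrho$, it is proved in \cite{BBCS18} that the limit is GSE for $\varrho>1/2$, GOE for $\varrho=1/2$ and Gaussian for $\varrho<1/2$. Monotonicity extends the GSE limit to walls dominated by a solvable wall with $\varrho>1/2$. That comparison does not reach $h_c$ in general, and it says nothing when $\omega$ has a tail heavier than exponential. Ginsburg \cite{Gin} proved pinning and Gaussian fluctuations for general light-tailed weights, assuming that the excess free energy is positive. Thus (3) is essentially his result, and we include a short proof under \eqref{tail}. To our knowledge the other parts are new. They concern a fixed wall, unlike weak universality results such as \cite{Par19,Yan26}, where the model is tuned with the scale. The behavior also differs from that of a line which the path may cross. There the threshold is trivial \cite{BSS14} and the transition has infinite order \cite{SSZ21}.

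We do not obtain the whole conjectured picture. One expects a GOE limit at $h_c$ and $F(h_c+\delta)\asymp\delta^2$, and we prove neither. We also do not treat positive temperature.

There is no formula for $h_c$, so the proof must be geometric. Lipowsky and Fisher \cite{LF86} argued that a path held at distance $x$ from a wall loses free energy at rate $1/x$. We prove a version of this which holds for all paths simultaneously (Theorem \ref{hardy}). One direct consequence is their prediction that $1/x$ is the borderline between short-range and long-range attraction.

\begin{thm}\label{long}
Forbid the wall vertices other than the endpoints, and give each vertex with $i>j$ the weight $w_{i,j}+g(i-j)^{-\alpha}$, where $g,\alpha>0$. If $\alpha<1$, the excess free energy is positive for every $g$. If $\alpha\ge1$, it vanishes for all sufficiently small $g$.
\end{thm}

Several ideas come from earlier work. Accumulating small contributions over many scales is the strategy of \cite{BSS14}. Our induction in Section 3, in which the two ends of a path are treated at a smaller scale, resembles the local time estimate of \cite{SSZ21}. The upper bound in (4) combines the Harris-type argument of \cite{CCFS86} with a variance bound in the style of \cite{NP95}. Exact solvability enters only through quoted results about the model without wall weights.

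\medskip
\noindent\textbf{Outline:} Section 2 states the two results behind the theorems above and explains the argument. Section 3 proves the Hardy inequality. Section 4 turns it into a coarse-graining inequality for the set of contacts with the wall. Section 5 derives the three phases. The appendix contains the quoted inputs and two concentration lemmas.

\section{Main Results}

Throughout, $c$ and $C$ are positive constants which may change from line to line. In Sections 3 and 4 and in the appendix they do not depend on the wall.

For integers $a<b$, define $L^h(a,b)$ like $L_n^h$, with endpoints $(a,a)$ and $(b,b)$. Let $k(a,b)$ be the \emph{Dirichlet} passage time, in which the path must avoid the wall between its endpoints, and set $k(a,a)=0$. A path through $(b,b)$ can be rerouted through $(b+1,b-1)$, which has nonnegative weight. Hence, for $a<b<d$,
\begin{equation}\label{super}
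k(a,d)\ge k(a,b)+k(b,d),\qquad L^h(a,d)\ge L^h(a,b)+L^h(b,d).
\end{equation}
We measure the total effect of the wall by
$$D_n^h:=\max_{0\le a<b\le n}\big(L^h(a,b)-k(a,b)\big).$$

\begin{thm}\label{dir}
Assume \eqref{tail}. If $h<h_c$, then $\E D_n^h=o(n^{1/3})$. If $h=h_c$, then $cn^{1/3}\le\E D_n^h\le Cn^{1/3}$ for large $n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}(1), given Theorem \ref{dir}]
After a shift by one column, $k(0,n)$ is the solvable half-space passage time with $\varrho=1$. It has the stated GSE limit by \cite[Theorem 1.4]{BBCS18}. Since $0\le L_n^h-k(0,n)\le D_n^h$, so does $L_n^h$.
\end{proof}

\begin{rk}
The proof bounds the effect of the wall uniformly over all endpoints, including endpoints off the wall. So for $h<h_c$, any limit theorem for the Dirichlet model under KPZ scaling transfers to the wall $\omega+h$.
\end{rk}

To state the Hardy inequality, we assign to the vertex $(i,j)$ the \emph{time} $t=i+j$ and the \emph{position} $x=i-j$. A path is then a function $\pi$ on an interval of integer times, with steps $\pm1$. It is a \emph{half-space path} if $\pi\ge0$. Let $w(\pi)$ be the sum of the weights $w$ over all vertices of $\pi$ except the first. Let $K(p,q)$ be the maximum of $w(\pi)$ over \emph{all} paths from $p$ to $q$ in the plane. Write $K_\pi(s,t)$ for the value of $K$ between the vertices of $\pi$ at times $s\le t$. These quantities involve neither $\omega$ nor $h$.

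\begin{defn}
Let $\pi$ be a half-space path on $[s,t]$. List $s$, $t$ and the zeros of $\pi$ as $s=t_0<\dots<t_m=t$. The \emph{toll} of $\pi$ is
$$\tau(\pi):=\sum_{l=1}^m(t_l-t_{l-1})^{1/3}+\sum_{s<r\le t}\frac1{1+\pi(r)}.$$
\end{defn}

\begin{thm}[Hardy inequality]\label{hardy}
There are $\iota,C>0$ such that for all $T\ge1$,
$$\E\Big[\sup_\pi\big(w(\pi)+\iota\,\tau(\pi)-K_\pi(s,t)\big)\Big]\le CT^{1/3}.$$
The supremum is over all half-space paths $\pi$ on intervals $[s,t]\subset[0,T]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{long}, given Theorem \ref{hardy}]
The passage time is superadditive as in \eqref{super}. So its growth rate is the supremum over $n$ of its mean divided by $n$. If $\alpha\ge1$ and $g\le\iota/2$, the potential collected by $\pi$ is at most $\iota\tau(\pi)$. By Theorem \ref{hardy} and Proposition \ref{apriori}(b), the mean is then $4n+O(n^{1/3})$.

If $\alpha<1$, use a path confined to $x\le Cn^{2/3}$, as in Proposition \ref{apriori}(b). The mean is at least $4n-Cn^{1/3}+cg\,n^{1-2\alpha/3}$, which exceeds $4n$ for large $n$.
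\end{proof}

We now explain why Theorem \ref{hardy} forces a sharp transition. Suppose that $F(h)=0$. Then in a block of $\ell$ wall sites the wall can give a path at most about $\ell^{1/3}$. If an optimal path visits $\nu(\ell)$ such blocks, it gains at most about $r(\ell)=\ell^{1/3}\nu(\ell)$. By the Hardy inequality, it has to pay a multiple of the sum of $r(\ell')$ over \emph{all} dyadic $\ell'\ge\ell$. This leaves two possibilities.
\begin{itemize}
\item The sum of the $r(\ell)$ is $O(n^{1/3})$. Then $r(\ell)=o(n^{1/3})$ at some scale, and the wall has no effect.
\item The terms $r(\ell)$ grow geometrically as $\ell$ decreases. Then the path has at least $n^{1/3+\kappa}$ contacts, and any increase of $h$ makes $F$ positive.
\end{itemize}
The second possibility can occur only at $h_c$.

\section{A Hardy inequality for half-space paths}

The geometric input is that a geodesic is never tangent to a line chosen in advance. We first prove this for the directed landscape $\cL$, whose properties are recalled in Proposition \ref{landscape}.

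\begin{lem}\label{tangent}
Almost surely, $\cL$ has no geodesic $\gamma:[u,v]\to[0,\infty)$ which vanishes at some time in $(u,v)$.
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of values $\min_{[a,b]}\gamma$, where $\gamma$ is any geodesic and $[a,b]$ is a rational interval in the interior of its domain. By Proposition \ref{landscape}(b), it suffices to use geodesics with rational endpoints. Hence $\mathcal S$ is almost surely countable. By translation invariance, $\P(x\in\mathcal S)$ does not depend on $x$. By Fubini's theorem it is zero, and we take $x=0$.
\end{proof}

\begin{lem}\label{defect}
For all $\eta,\varepsilon\in(0,1)$ there is $\delta\in(0,1)$ such that, for all large $T$, the following holds with probability at least $1-\varepsilon$. Let $\pi$ be any half-space path on an interval $[u,v]\subset[0,T]$. Suppose that $\pi(u),\pi(t),\pi(v)\le\delta T^{2/3}$ for some $t\in[u+\eta T,v-\eta T]$. Then there are $u\le a\le b\le v$ such that
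$$K_\pi(u,a)+K_\pi(a,b)+K_\pi(b,v)\le K_\pi(u,v)-\delta T^{1/3}.$$
\end{lem}

\begin{proof}
Otherwise there are $T_m\to\infty$ such that the statement with $\delta=1/m$ fails with probability greater than $\varepsilon$. Rescale time by $T_m$ and position by $T_m^{2/3}$, and let $K^m$ be the centered and rescaled field of Proposition \ref{landscape}(a). Pass to a subsequence and use Skorokhod's representation. We may then assume that almost surely $K^m\to\cL$ locally uniformly and the variables $Y_{T_m}$ of Proposition \ref{apriori} converge.

With probability at least $\varepsilon$, the statement fails for infinitely many $m$. Fix such an outcome, and let $\pi_m$ on $[u_m,v_m]$ be the rescaled offending paths. Thus, for all $u_m\le a\le b\le v_m$,
\begin{equation}\label{near}
K^m_{\pi_m}(u_m,a)+K^m_{\pi_m}(a,b)+K^m_{\pi_m}(b,v_m)\ge K^m_{\pi_m}(u_m,v_m)-1/m .
\end{equation}
In this proof $C$ may depend on the outcome. The endpoints of $\pi_m$ stay bounded and $v_m-u_m\ge2\eta$. So the right side of \eqref{near} is at least $-C$.

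We bound the left side by Proposition \ref{apriori}(a). Taking $a=b$ gives
$$\pi_m(a)^2\le C+C\log(1+\pi_m(a)),$$
so the paths are uniformly bounded. Taking $a<b$ then gives $|\pi_m(b)-\pi_m(a)|^2\le C(b-a)$. Hence a subsequence converges uniformly to a continuous path $\gamma:[u,v]\to[0,\infty)$, which vanishes at some time in $[u+\eta,v-\eta]$.

Write $\cL_\gamma(a,b)$ for the value of $\cL$ between the points of $\gamma$ at times $a<b$. Passing to the limit in \eqref{near}, we get for $u<a<b<v$ that
$$\cL_\gamma(u,a)+\cL_\gamma(a,b)+\cL_\gamma(b,v)\ge\cL_\gamma(u,v).$$
The reverse triangle inequality forces equality here. It also forces $\cL_\gamma(u,a)+\cL_\gamma(a,b)=\cL_\gamma(u,b)$. So $\cL_\gamma$ is additive over every partition, which means that $\gamma$ is a geodesic. This contradicts Lemma \ref{tangent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardy}]
The constant $\iota$ will be chosen last. For a half-space path $\pi$ on $[s,t]$, put
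$$V(\pi):=w(\pi)+\iota\tau(\pi)-K_\pi(s,t)\le\iota\tau(\pi).$$
Cutting a path into pieces cannot decrease the total toll, because $x^{1/3}$ is subadditive. So if we cut $\pi$ at times $s=s_0\le\dots\le s_m=t$ into pieces $\pi_l$, then
\begin{equation}\label{cut}
V(\pi)\le\sum_lV(\pi_l)-\Big(K_\pi(s,t)-\sum_lK_\pi(s_{l-1},s_l)\Big)\le\sum_lV(\pi_l).
\end{equation}
Let $U(s,t)\ge0$ be the supremum of $V$ over half-space paths with times in $[s,t]$. It increases with the interval, and it is subadditive by \eqref{cut}. It depends only on the weights at times in $(s,t]$, and $U(t-1,t)\le2\iota$. Therefore Lemma \ref{khas} applies to it.

By monotonicity it suffices to consider $T=2^N$. Put $U=U(0,T)$ and $u_N=T^{-1/3}\E U$. Subadditivity gives $u_N\le2u_{N-1}$ for $N\ge2$.

Fix $\eta=2^{-m}$ and $\varepsilon\in(0,1)$, and take $\delta$ from Lemma \ref{defect}. Let $\mathcal E$ be the event that the conclusion of that lemma holds and $3U\le\delta T^{1/3}$. For large $N$, Markov's inequality gives $\P(\mathcal E^c)\le\varepsilon+3u_N/\delta$. Let $U^*$ be the maximum of $U(j\eta T,(j+1)\eta T)$ over $0\le j<1/\eta$. We claim that
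\begin{equation}\label{ends}
U\le4U^*+9\iota\delta^{-1}T^{1/3}\qquad\text{on }\mathcal E.
\end{equation}

Take a half-space path $\pi$, and call a time $t$ \emph{near} if $\pi(t)\le\delta T^{2/3}$. A piece of $\pi$ with no near time in its interior has toll at most
$$T^{1/3}+\delta^{-1}T^{1/3}+1\le3\delta^{-1}T^{1/3}.$$
So we may assume that near times exist. Cut $\pi$ at the first and last of them, $u$ and $v$. The two outer pieces contribute at most $6\iota\delta^{-1}T^{1/3}$. For the middle piece there are two cases.

\emph{Case 1.} Some time in $[u+\eta T,v-\eta T]$ is near. Cut the middle piece at the times $a,b$ given by Lemma \ref{defect}. By the first inequality in \eqref{cut}, its value is at most $3U-\delta T^{1/3}\le0$.

\emph{Case 2.} No such time is near. Then the middle piece splits into two pieces of duration at most $\eta T$, and possibly a central piece with no near time. Each short piece has value at most $2U^*$. The central piece has value at most $3\iota\delta^{-1}T^{1/3}$. This proves \eqref{ends}.

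By Lemma \ref{khas},
$$\E U^*\le C\log(2/\eta)\big((\eta T)^{1/3}u_{N-m}+\iota\big),\qquad \|U\|_2\le C\big(T^{1/3}u_N+\iota\big).$$
We use \eqref{ends} on $\mathcal E$ and the Cauchy--Schwarz inequality on $\mathcal E^c$. For $N\ge N_1$ this gives
$$u_N\le C\eta^{1/3}\log(2/\eta)\,u_{N-m}+C\big(\varepsilon+3u_N/\delta\big)^{1/2}u_N+C_1\iota .$$
Here $C$ is absolute, while $N_1$ and $C_1$ depend on $\eta$ and $\varepsilon$ but not on $\iota$. Choose $\eta$ so that the first coefficient is at most $1/4$. Choose $\varepsilon$ so that $C\sqrt{2\varepsilon}\le1/4$. Since $U\le2\iota T$, we may enlarge $C_1$ so that $u_N\le C_1\iota$ for $N<N_1$. Finally choose $\iota$ so that $12C_1\iota\le\varepsilon\delta$.

We show by induction that $u_N\le2C_1\iota$ for all $N$. If this holds at all earlier levels, then $u_N\le4C_1\iota$, and so $3u_N/\delta\le\varepsilon$. The recursion then gives $u_N\le\frac12C_1\iota+\frac14u_N+C_1\iota$, that is, $u_N\le2C_1\iota$.
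\end{proof}

\section{Coarse-graining of the contact set}

A path is optimized between consecutive contacts with the wall independently of $\omega$. So the problem reduces to the choice of a set of contacts.

\subsection{Reduction to one dimension}

For a finite set $A=\{a_0<\dots<a_m\}\subset\Z$, define its \emph{deficit} and its \emph{gain} by
$$\Def(A):=k(a_0,a_m)-\sum_{l=1}^mk(a_{l-1},a_l),\qquad \cG(A):=\sum_{a\in A}(\omega_a+h)-\Def(A).$$
Both are zero for the empty set. By \eqref{super}, $\Def$ is nonnegative and increasing under inclusion.

Suppose that $A$ is split into consecutive pieces $A_1,A_2,\dots$, and let $A'$ consist of the first and last point of each piece. Directly from the definition,
\begin{equation}\label{split}
\cG(A)=\sum_l\cG(A_l)-\Def(A').
\end{equation}

For an interval $I$ of integers, put $X(I):=\max_{A\subset I}\cG(A)\ge0$, and let $X_n:=X([0,n))$. By \eqref{split}, $X$ is subadditive when an interval is split. Its values on disjoint intervals are independent. It is convex and nondecreasing in $h$.

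Decomposing a path at its contacts gives
$$L^h(a,b)-k(a,b)=\max_{A\subset(a,b)}\Big[\sum_{i\in A}(\omega_i+h)-\Def(A\cup\{a,b\})\Big].$$
The right side is at most $X((a,b))$. Conversely, we can take $a$ and $b$ to be the extreme points of a set which maximizes $\cG$. Therefore
\begin{equation}\label{DX}
D_n^h\le X([0,n])\le D_n^h+2\max_{0\le i\le n}(\omega_i+h)_+ .
\end{equation}

\begin{lem}\label{basic}
For $0\le a<b\le n$ and with $Y=Y_{2n}$ from Proposition \ref{apriori},
\begin{equation}\label{LX}
\big|L^h(a,b)-4(b-a)-X((a,b))\big|\le CYn^{1/3}.
\end{equation}
If $\E\omega_+<\infty$, then $F$ exists almost surely and is finite, convex and nondecreasing. Moreover, with an absolute constant $C_*$,
\begin{equation}\label{FX}
nF(h)\le\E X_n\le(n+1)F(h)+C_*n^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
We have $k(a,b)\le L^h(a,b)\le k(a,b)+X((a,b))$. For a nonempty set $A\subset(a,b)$ with extreme points $a'\le b'$, we also have
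$$L^h(a,b)\ge k(a,a')+k(a',b')+k(b',b)+\cG(A).$$
So \eqref{LX} follows from Proposition \ref{apriori}(b).

By the subadditive ergodic theorem, $X_n/n$ converges almost surely and in $L^1$ to $\inf_n\E X_n/n$. By \eqref{LX} and the Borel--Cantelli lemma, this limit is $F(h)$. This gives the properties of $F$ and the first inequality in \eqref{FX}. By \eqref{super}, $\E L_n^h\le(4+F(h))n$ for all $n$. Applying \eqref{LX} to $L^h_{n+1}$ gives the second inequality.
\end{proof}

If $\E\omega_+=\infty$, then $F=\infty$, because $L_n^h\ge\sum_{0<i<n}(\omega_i+h)_+$.

\subsection{The coarse-graining inequality}

Let $n=2^N$. For $0\le j\le N$, a \emph{$j$-block} is a dyadic subinterval of $[0,n)$ of length $2^j$. For $A\subset[0,n)$, let $\nu_j(A)$ be the number of $j$-blocks which meet $A$. We set $\nu_j(\emptyset)=1$. We first rewrite the Hardy inequality in these terms.

\begin{lem}\label{toll}
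There are an absolute constant $\iota_1>0$ and a random variable $R_n\ge0$, with $\E R_n\le Cn^{1/3}$, such that for all $A\subset[0,n)$,
$$\Def(A)\ge\iota_1\sum_{j=0}^N2^{j/3}\nu_j(A)-R_n .$$
\end{lem}

\begin{proof}
The empty set behaves like a single point, so assume that $A$ is nonempty. Let $g_1,\dots,g_m$ be its gaps. Concatenate the optimal Dirichlet excursions between consecutive points of $A$. This gives a half-space path $\pi$ with
$$w(\pi)\ge\sum_lk(a_{l-1},a_l),\qquad \tau(\pi)\ge\sum_lg_l^{1/3}.$$
By Proposition \ref{apriori}(b), the value of $K$ between its endpoints is at most $k(a_0,a_m)+CY_{2n}n^{1/3}$. With $U$ as in Section 3, we obtain
$$\Def(A)\ge\iota\sum_lg_l^{1/3}-U(0,2n)-CY_{2n}n^{1/3}.$$

The $j$-blocks which meet $A$ lie in the $2^j$-neighborhood of $A$. Comparing lengths gives $\nu_j(A)\le2+\sum_l\min(2,g_l2^{-j})$. Since $\sum_{j\ge0}2^{j/3}\min(2,g2^{-j})\le Cg^{1/3}$, we get
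$$\sum_{j=0}^N2^{j/3}\nu_j(A)\le Cn^{1/3}+C\sum_lg_l^{1/3}.$$
The lemma now follows from Theorem \ref{hardy}.
\end{proof}

From now on assume \eqref{tail}. Let $A^*\subset[0,n)$ be a set with $\cG(A^*)=X_n$, and define
$$\chi_j:=2^{-j/3}\,\E X_{2^j},\qquad r_j:=2^{(j-N)/3}\,\E\nu_j(A^*),$$
$$q_j:=\sum_{l=j}^N2^{(j-l)/3}r_l,\qquad S_j:=\sum_{l=j}^Nr_l .$$
All of these depend on $h$, and the last three also depend on $N$. We will use that
\begin{equation}\label{qS}
S_j\ge r_N=1,\qquad q_j\le S_j,\qquad \sum_{l=j}^Nq_l\le5S_j .
\end{equation}

Fix $h_0\ge0$. For $\theta\in(0,1]$ put $\lambda_j=\theta2^{j/3}$. By \eqref{tail}, there is $j_0(\theta)$ such that
$$\lambda_j\ge h_0\quad\text{and}\quad 2^j\,\P(\omega>\lambda_j)\le1\qquad\text{for all }j\ge j_0(\theta).$$

\begin{prop}[Coarse-graining inequality]\label{key}
There is an absolute constant $C_0$ such that for all $h\le h_0$, $\theta\in(0,1]$ and $j_0(\theta)\le j\le N$,
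\begin{equation}\label{star}
\chi_N+(\iota_1S_j-C_0)_+\le C_0\,\chi_j\,q_j+C_0\,\theta S_j .
\end{equation}
\end{prop}

\begin{proof}
Split $A^*$ according to the $j$-blocks $B$ which it meets. By \eqref{split},
$$X_n+\Def(A')=\sum_B\cG(A^*\cap B).$$
For $l\ge j$, the set $A'$ meets the same $l$-blocks as $A^*$. So Lemma \ref{toll} and $\Def\ge0$ give $\E\Def(A')\ge n^{1/3}(\iota_1S_j-C)_+$.

It remains to bound the right side. Define $\widetilde X$ like $X$, with each $\omega_i$ replaced by $\omega_i\wedge\lambda_j$. Since $\lambda_{l+1}-\lambda_l\le\lambda_l$, we have $(\omega_i-\lambda_j)_+\le\sum_{l\ge j}\lambda_l1_{\{\omega_i>\lambda_l\}}$. Hence
\begin{equation}\label{two}
\sum_B\cG(A^*\cap B)\le\sum_{B\cap A^*\ne\emptyset}\widetilde X(B)+\sum_{l\ge j}\lambda_l\,\#\{i\in A^*:\omega_i>\lambda_l\}.
\end{equation}

For the first sum, note that $\E\widetilde X(B)\le2^{j/3}\chi_j$ and $\widetilde X(\{i\})\le2\lambda_j$. By Lemma \ref{khas}, the independent variables
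$$Z_B=\frac{\widetilde X(B)}{C\,2^{j/3}(\chi_j+\theta)}$$
satisfy $\E e^{Z_B}\le2$. Also $2^{j/3}\sum_{l=j}^N\E\nu_l(A^*)=n^{1/3}q_j$. So by Lemma \ref{tree}, the first sum in \eqref{two} has mean at most $C(\chi_j+\theta)q_jn^{1/3}$.

For the second sum, first let $l\le N$. For each $l$-block $B$, put $Z_B=\#\{i\in B:\omega_i>\lambda_l\}$. These variables are independent, and $\E e^{Z_B}\le e^{e-1}$ by the choice of $j_0$. By Lemma \ref{tree}, the $l$-th term has mean at most $5\theta q_ln^{1/3}$. The terms with $l>N$ have total mean at most $\sum_{l>N}\lambda_l\,n2^{-l}\le2\theta n^{1/3}$. Adding these bounds and using \eqref{qS} proves \eqref{star}.
\end{proof}

\section{The three phases}

We first prove the last assertion of Theorem \ref{main}. We may assume that $\E\omega_+<\infty$. Fix $h$. Choose a large $x$ for which $\Lambda=x^3\P(\omega>x)$ is large, and let $n=\lceil1/\P(\omega>x)\rceil$. Since $X_n\ge\max_{0\le i<n}(\omega_i+h)_+$,
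$$\E X_n\ge(1-e^{-1})(x+h)\ge c\Lambda^{1/3}n^{1/3}.$$
For large $\Lambda$, \eqref{FX} forces $F(h)>0$.

In the rest of this section we assume \eqref{tail}, and $c$ and $C$ may depend on the law of $\omega$.

\subsection{The critical point and the Dirichlet phase}

Taking $n=1$ in \eqref{FX} shows that $F(h)>0$ for large $h$. Fix $h_0\ge0$ with $F(h_0)>0$. Set
$$h_c:=\sup\{h:F(h)=0\},\qquad \theta_0:=\min\big(1,\iota_1/(4C_0)\big),\qquad j_1:=j_0(\theta_0).$$

\begin{prop}\label{crit}
The threshold $h_c$ is finite and $F(h_c)=0$. For $h\le h_c$ we have $\chi_j(h)\le C_*$ for all $j$. At the threshold, $\chi_j(h_c)\ge\theta_0$ for all $j\ge j_1$.
\end{prop}

\begin{proof}
Suppose that $h\le h_0$ and $\chi_j(h)<\theta_0$ for some $j\ge j_1$. With $\theta=\theta_0$, the right side of \eqref{star} is at most $\iota_1S_j/2$. Hence $\chi_N\le C_0$ for all $N\ge j$, and $F(h)=0$ by \eqref{FX}.

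Since $X(I)\le\sum_{i\in I}(\omega_i+h)_+$, we have $\chi_{j_1}(h)\to0$ as $h\to-\infty$. So $h_c>-\infty$. As $F$ is continuous, $F(h_c)=0$ and $h_c<h_0$. The bound $\chi_j\le C_*$ is then \eqref{FX}.

Finally, $\chi_j$ is continuous in $h$. If $\chi_j(h_c)<\theta_0$ for some $j\ge j_1$, the first paragraph would give $F(h)=0$ for some $h>h_c$, which is impossible.
\end{proof}

The next lemma is the precise form of the alternative described in Section 2.

\begin{lem}\label{alt}
There is an absolute constant $C_2\ge1$ such that for all $h\le h_c$ and $\theta\in(0,1]$,
\begin{align}
S_j&\le C_2(r_j+1) &&\text{for } j_1\le j\le N,\label{grow}\\
\chi_N&\le C_2\Big(\frac1{N-j+1}+\theta\Big)S_j &&\text{for } j_0(\theta)\le j\le N.\label{avg}
\end{align}
\end{lem}

\begin{proof}
Taking $\theta=\theta_0$ in \eqref{star} and using $\chi_j\le C_*$ gives
$$\tfrac34\iota_1S_j\le C_0+C_0C_*q_j .$$
Since $\nu_l\le\nu_j$ for $l\ge j$, each term in the definition of $q_j$ is at most $r_j$. Hence $q_j\le mr_j+2^{-m/3}S_j$ for every integer $m\ge1$. Choosing $m$ with $C_0C_*2^{-m/3}\le\iota_1/4$ proves \eqref{grow}.

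Next, \eqref{star} gives $\chi_N\le C_0C_*q_l+C_0\theta S_j$ for each $l\in[j,N]$. Averaging over $l$ and using \eqref{qS} proves \eqref{avg}.
\end{proof}

The dependence of the gain on $h$ is through the term $h|A|$. So if $A^*$ is optimal at $h$, then for $\delta>0$,
\begin{equation}\label{convex}
X_n(h+\delta)\ge X_n(h)+\delta|A^*| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{dir}]
Let $h<h_c$. By \eqref{convex} and Proposition \ref{crit},
$$\E|A^*|\le C_*n^{1/3}/(h_c-h).$$
Since $\nu_j(A^*)\le|A^*|+1$, the quantity $r_{j_1}$ is bounded uniformly in $N$. By \eqref{grow}, there is $C(h)$ such that $S_j\le S_{j_1}\le C(h)$ for all $j_1\le j\le N$.

Now apply \eqref{avg} with $j=\max(j_1,j_0(\theta))$. It gives $\limsup_N\chi_N\le C_2C(h)\theta$. As $\theta$ is arbitrary, $\chi_N\to0$. Since $X_n$ increases with $n$, we get $\E X_n=o(n^{1/3})$ along all integers, and \eqref{DX} gives the first claim.

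At $h=h_c$, Proposition \ref{crit} shows that $\E X_n$ is of order $n^{1/3}$. By \eqref{tail},
$$\E\max_{0\le i\le n}(\omega_i+h)_+=o(n^{1/3}).$$
So \eqref{DX} gives the second claim.
\end{proof}

\subsection{Behavior at and near the critical point}

\begin{proof}[Proof of the lower bound in Theorem \ref{main}(4)]
Take $h=h_c$. Choose $\theta>0$ and an integer $\ell$ with $2C_2^2(\ell^{-1}+\theta)\le\theta_0$. Since $\chi_N\ge\theta_0$, inequality \eqref{avg} shows that $S_{N-\ell}\ge2C_2$ for all large $N$.

Hence $S_j\ge2C_2$ for $j_1\le j\le N-\ell$, and for these $j$ inequality \eqref{grow} gives $r_j\ge S_j/(2C_2)$. Therefore
$$S_{j+1}=S_j-r_j\le2^{-\kappa}S_j,\qquad\text{where }2^{-\kappa}:=1-\frac1{2C_2}.$$
The constant $\kappa>0$ is absolute. Iterating, $r_{j_1}\ge S_{j_1}/(2C_2)\ge cn^\kappa$. So for large $n=2^N$,
$$\E|A^*|\ge cn^{1/3+\kappa}.$$
By \eqref{convex}, $\E X_n(h_c+\delta)\ge c\delta n^{1/3+\kappa}$. Let $n$ be the least power of two with $c\delta n^\kappa\ge2C_*$. Then \eqref{FX} gives
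$$F(h_c+\delta)\ge\frac{C_*n^{1/3}}{n+1}\ge c\,\delta^{2/(3\kappa)}.\qedhere$$
\end{proof}

For the remaining bounds we compare the variance with the number of contacts. For fixed $h$, the path which attains $L_n^h$ is almost surely unique. Let $\mathcal C_n$ be its number of wall vertices other than the endpoints, so that $\partial_h\E L_n^h=\E\mathcal C_n$.

\begin{lem}\label{var}
For every $h$ we have $(\E\mathcal C_n)^2\le n\Var L_n^h$. For $h\le h_0$ and $n\ge2$,
$$(\Var L_n^h)^{1/2}\le C\big(\E X_{n-1}+n^{1/3}\big).$$
\end{lem}

\begin{proof}
A path through $(i,i)$ passes through $v_i=(i,i-1)$. As a function of the weight $w_{v_i}$, the passage time is Lipschitz. Its derivative is the indicator $I_i$ that the optimal path uses $v_i$, and $I_i$ is nondecreasing in $w_{v_i}$. Integration by parts for the exponential law gives
$$\operatorname{Cov}(L_n^h,w_{v_i})=\E[w_{v_i}I_i]\ge\E I_i .$$
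The variables $w_{v_i}-1$ are orthonormal. By Bessel's inequality and the Cauchy--Schwarz inequality,
$$\Var L_n^h\ge\sum_{i=1}^n(\E I_i)^2\ge\frac{(\E\mathcal C_n)^2}{n}.$$

For the second bound, define $\widetilde X_n$ like $X_n$, with each $\omega_i$ replaced by $\omega_i\wedge n^{1/3}$. Then
$$X_n\le\widetilde X_n+\sum_{0\le i<n}(\omega_i-n^{1/3})_+ .$$
Since $\P(\omega>x)\le Cx^{-3}$, the last sum has mean at most $Cn^{1/3}$ and variance at most $Cn^{2/3}$. By Lemma \ref{khas}, $\|\widetilde X_n\|_2\le C(\E X_n+n^{1/3})$. The claim now follows from \eqref{LX}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
At $h_c$ we have $\E X_n\le C_*n^{1/3}$. So \eqref{LX} and Lemma \ref{var} give the bound on the mean and the upper bound on the variance.

For the lower bound, $\E L_n^{h_c}\le4n$ by superadditivity. On the other hand, for large $n$,
$$\P\big(L_n^{h_c}\ge4n+n^{1/3}\big)\ge\P\big(k(0,n)\ge4n+n^{1/3}\big)\ge c,$$
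because the GSE law is unbounded above. Hence the variance is at least $cn^{2/3}$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}(4)]
Put
$$y(h)=C'+n^{-1/3}(\E L_n^h-4n).$$
By \eqref{LX}, we can choose the constant $C'$ so that $y(h)\ge1+n^{-1/3}\E X_{n-1}$ for all $h$. Lemma \ref{var} then gives, for $h\le h_0$,
$$y'(h)=n^{-1/3}\E\mathcal C_n\le Cn^{1/2}y(h).$$
Also $y(h_c)\le C'$. Take $n=\lfloor\delta^{-2}\rfloor$. Gronwall's inequality gives $y(h_c+\delta)\le C$. By \eqref{FX},
$$F(h_c+\delta)\le\frac{\E X_{n-1}}{n-1}\le Cn^{-2/3}\le C\delta^{4/3}.\qedhere$$
\end{proof}

\subsection{The bound phase}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Fix $h>h_c$, and allow constants to depend on $h$. For $a<b<d$, define
$$\Delta(a,b,d):=L^h(a,d)-L^h(a,b)-L^h(b,d)\ge0 .$$
By subadditivity, $X((a,d))\le X((a,b))+(\omega_b+h)_++X((b,d))$. Together with \eqref{LX}, this gives
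$$\|\Delta(a,b,d)\|_2\le C(d-a)^{1/3}.$$

Fix $\ell$. Divide $[0,n]$ into $m=\lfloor n/\ell\rfloor$ intervals, all of length $\ell$ except the last, which has length less than $2\ell$. Reach this partition by repeatedly splitting each group of intervals into two nearly equal halves. Then $L_n^h$ is the sum of the $m$ independent passage times across these intervals, plus one term $\Delta$ for each split.

The splits at depth $e$ involve disjoint sets of weights, so their terms are independent. There are at most $2^e$ of them, each on an interval of length at most $Cn2^{-e}$, and $2^e\le2m$. So the sum of all the terms $\Delta$ has standard deviation at most
$$C\sum_{e:\,2^e\le2m}2^{e/2}(n2^{-e})^{1/3}\le Cn^{1/2}\ell^{-1/6}.$$

Put $\sigma_n^2=n^{-1}\Var L_n^h$. We have shown that $\limsup_n|\sigma_n-\sigma_\ell|\le C\ell^{-1/6}$, so $\sigma_n$ converges to some $\sigma$. Apply the central limit theorem for fixed $\ell$, and then let $\ell\to\infty$. This shows that $n^{-1/2}(L_n^h-\E L_n^h)$ converges in law to $N(0,\sigma^2)$. By \eqref{LX} and \eqref{FX}, $\E L_n^h=(4+F(h))n+O(n^{1/3})$.

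Finally, convexity in $h$ gives $\E\mathcal C_n\ge(\E L_n^h-\E L_n^{h_c})/(h-h_c)$. By the first part of Lemma \ref{var}, $\sigma\ge F(h)/(h-h_c)>0$.
\end{proof}

\appendix
\section{A priori estimates and concentration}

We first record the facts about exponential last passage percolation used above. Vertices are written as (time, position).

\begin{prop}\label{apriori}
For each $T\ge2$ there is a random variable $Y_T\ge1$, with $\P(Y_T>y)\le Ce^{-cy}$ uniformly in $T$, such that the following hold.
\begin{enumerate}
\item[(a)] For all $p=(s,x)$ and $q=(t,z)$ joined by a path, with $0\le s<t\le T$,
$$K(p,q)\le2(t-s)-c\,\frac{(x-z)^2}{t-s}+T^{1/3}\Big(Y_T+C\log\big(1+|x|T^{-2/3}\big)\Big).$$
\item[(b)] For all $0\le a<b\le T/2$,
$$4(b-a)-Y_TT^{1/3}\le k(a,b)\le K\big((2a,0),(2b,0)\big)\le4(b-a)+Y_TT^{1/3}.$$
The lower bound remains true when paths are confined to $x\le CT^{2/3}$.
\end{enumerate}
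\end{prop}

\begin{proof}
These follow by union bounds from \cite[Theorem 4.2]{BGZ21}, which extends estimates of \cite{BSS14}. That theorem concerns a parallelogram of duration $\ell$ and width of order $\ell^{2/3}$, with slope bounded away from $\pm1$. Put
$$\Gamma(p,q)=(t-s)+\sqrt{(t-s)^2-(x-z)^2}.$$
Outside an event of probability $Ce^{-cy}$, all $p$ in the first third and $q$ in the last third of the parallelogram satisfy $K(p,q)\le\Gamma(p,q)+y\ell^{1/3}$. They are also joined inside the parallelogram by a path of weight at least $\Gamma(p,q)-y\ell^{1/3}$.

For (a), note that $\Gamma(p,q)\le2(t-s)-(x-z)^2/(2(t-s))$. Consider first the pairs with $|x-z|\le0.9(t-s)$. Sort them by their dyadic duration $\ell$, by the least dyadic $R\ge1$ with $|x|\le RT^{2/3}$, and by $m=\lfloor|x-z|\ell^{-2/3}\rfloor$. Each class is covered by $CR(T/\ell)^{5/3}$ parallelograms. Apply the upper bound with $y$ replaced by
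$$y+C\log(2RT/\ell)+c'm^2 .$$
The failure probabilities sum to at most $Ce^{-cy}$. We have $\ell^{1/3}\log(2T/\ell)\le CT^{1/3}$. For small $c'$, the term $c'm^2\ell^{1/3}$ uses at most half of the curvature of $\Gamma$.

For a steeper pair of duration $\ell$, enlarge the rectangle spanned by $p$ and $q$ in $\Z^2$ to have sides $\ell$ and $\lceil\ell/20\rceil$. The one-point upper tail bound \cite{LR10} gives
$$\P\big(K(p,q)>1.6\,\ell+y\big)\le Ce^{-c(\ell+y)}.$$
A union bound over individual pairs costs an additional $C\log(2RT)$, and this completes the proof of (a).

The upper bounds in (b) follow from the definitions and (a). For the lower bound, apply the constrained estimate to rectangles of the form $1\le x\le C\ell^{2/3}$. For each dyadic $\ell$ we need $CT/\ell$ of them, and we replace $y$ by $y+C\log(2T/\ell)$. When $b-a$ is bounded, we simply use $k\ge0$.
\end{proof}

The directed landscape \cite{DOV22} is a random continuous function $\cL(s,x;t,z)$, defined for $s<t$. It satisfies the reverse triangle inequality, and its law is invariant under spatial translations. A continuous path is a geodesic if $\cL$ is additive along it. We rescale space and values by fixed constants so that the next statement holds as written.

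\begin{prop}\label{landscape}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(\cite{DV21})} As $T\to\infty$, the field
$$T^{-1/3}\Big(K\big((sT,xT^{2/3}),(tT,zT^{2/3})\big)-2(t-s)T\Big),$$
with arguments rounded to the lattice, converges in law to $\cL$. The convergence is uniform on compact subsets of $\{s<t\}$.
\item[(b)] \textup{(\cite[Lemma 3.3]{Dau23}; see also \cite{Bha23})} Almost surely, geodesics between rational points are unique. Moreover, on any compact interval in the interior of its domain, every geodesic agrees with some geodesic between rational points.
\end{enumerate}
\end{prop}

The next lemma is a version of Khas'minskii's lemma for subadditive functionals.

\begin{lem}\label{khas}
Let $I$ be a finite interval of integers, indexing independent random elements. For each subinterval $J$, let $Q(J)\ge0$ be a function of the elements indexed by $J$. Suppose that $Q$ is increasing under inclusion, is subadditive when an interval is split, and satisfies $Q(\{i\})\le\lambda$ for all $i$. Then, with an absolute constant $C$,
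$$\E\exp\Big(\frac{Q(I)}{C(\E Q(I)+\lambda)}\Big)\le2 .$$
\end{lem}

\begin{proof}
Put $\mu=\E Q(I)$. Scan $I$ from left to right, and close the current piece as soon as its value exceeds $2\mu$. Every piece has value at most $2\mu+\lambda$. Given the pieces closed so far, the remaining elements have their original law. So by monotonicity and Markov's inequality, another piece is closed with conditional probability at most $1/2$. If fewer than $m$ pieces are closed, subadditivity gives $Q(I)\le m(2\mu+\lambda)$. Hence $\P\big(Q(I)>m(2\mu+\lambda)\big)\le2^{-m}$ for all $m\ge1$, which implies the claim.
\end{proof}

The last lemma limits how much a set of contacts can gain by selecting unusually good blocks. We use the notation of Section 4.

\begin{lem}\label{tree}
Fix $j\le N$. Let $Z_B\ge0$ be independent variables indexed by the $j$-blocks, with $\E e^{Z_B}\le e^2$. Then for any random set $A\subset[0,2^N)$, which may depend on these variables,
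$$\E\sum_{B\cap A\ne\emptyset}Z_B\le5\sum_{l=j}^N\E\nu_l(A).$$
\end{lem}

\begin{proof}
We may replace the empty set by $\{0\}$. The blocks of levels $j,\dots,N$ which meet $A$ form a subtree $\mathcal T$ of the binary tree. It contains the root, and $|\mathcal T|=\sum_{l=j}^N\nu_l(A)\ge1$. There are at most $4^m$ such subtrees with $m$ vertices.

Let $\zeta$ be the maximum, over all such subtrees, of $\sum_{B\in\mathcal T}Z_B-4|\mathcal T|$, where the sum runs over the $j$-blocks in $\mathcal T$. By independence,
$$\E e^\zeta\le\sum_{m\ge1}4^me^{2m}e^{-4m}<e .$$
Thus $\E\zeta<1$ by Jensen's inequality, and the lemma follows.
\end{proof}

\end{document}
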